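# Observability of the Schrödinger equation from relatively dense sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free Schrödinger equation on $\mathbb R^d$ is observable, in every time $T>0$, from every set containing a relatively dense family of balls of fixed radius. No periodicity or geometric control is assumed, and the cost has the optimal order $e^{C/T}$. The same cost follows for every open subset of a flat torus. For measurable sets, observability with a finite loss of derivatives is equivalent to thickness. Consequently, every bounded relatively dense damping gives polynomial energy decay for the Klein–Gordon equation. These results answer two questions of Green and Kleinhenz. We also treat arbitrary smooth bounded potentials in the plane and smooth almost periodic potentials in all dimensions.

## 1. Introduction

We ask for which sets $\Omega\subset\mathbb R^d$ one has
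$$\|u_0\|^2\le C\int_0^T\!\!\int_\Omega|e^{it\Delta}u_0|^2\,dx\,dt\qquad\text{for all }u_0\in L^2(\mathbb R^d).\tag{1}$$
Throughout, $\|\cdot\|$ is the $L^2$ norm, the Fourier transform is unitary, cubes are axis-parallel, and sets are measurable.

- $\Omega$ is **$(\gamma,L)$-thick** if $|\Omega\cap Q|\ge\gamma L^d$ for every cube $Q$ of side $L$.
- $\Omega$ is **$(r,L)$-dense** if, for every such cube, $\Omega\cap Q$ contains an open ball of radius $r$.
- A bounded function $a\ge0$ is **relatively dense** if $\inf_Q\int_Qa>0$, the infimum being over cubes of some fixed side $L$.

### Previous results

Thickness is necessary for (1), and it is sufficient when $d=1$ [HWW, MP, SSY]. For $d\ge2$, the known sufficient conditions all require more structure:

- the geometric control condition [BJ];
- $\Omega$ open and periodic [W, Tä], or measurable and periodic when $d=2$ [LM];
- a complement of finite measure [WWZ], or thickness at scales that shrink at infinity [LY1];
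- the comb geometric control condition of Green and Kleinhenz [GK].

Green and Kleinhenz give a simple relatively dense set that fails their condition. They ask [GK, Questions 1 and 2]:

1. Is the Schrödinger equation observable by every bounded, uniformly continuous, relatively dense function?
2. Does every relatively dense damping give polynomial energy decay for damped waves?

The second question also appears in [Su, Problem 2]. The best known rate in that generality is logarithmic [BJ, IS]. Wunsch [W] obtained the rate $t^{-1/2}$ for damping bounded below on a periodic open set.

On tori, every nonempty open set gives observability [J, BZ, AM]. The best known small-time bound on the cost for general open sets is a tower of $d$ exponentials, due to Le Balc'h and Yu [LY2]. The bound $e^{C/T}$ was known under geometric control and for strips [Mi].

### New results

**Theorem 1.** *If $\Omega\subset\mathbb R^d$ is $(r,L)$-dense, then for all $T>0$ and $u_0\in L^2(\mathbb R^d)$,*
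$$\|u_0\|^2\le\exp\Big(C_d\Big(\frac Lr\Big)^d\log^2\Big(\frac Lr\Big)\Big(1+\frac{L^2}T\Big)\Big)\,\frac1T\int_0^T\!\!\int_\Omega|e^{it\Delta}u_0|^2\,dx\,dt .$$
*The order $e^{C/T}$ as $T\to0$ is optimal whenever the complement of $\Omega$ contains a ball.*

Let $a$ be uniformly continuous and relatively dense. Then $a\ge 2c>0$ at some point of every cube of a fixed size, so $\{a>c\}$ is $(r,L)$-dense for some $r,L$. Theorem 1 therefore answers Question 1. Together with the known necessary condition, it shows that **a bounded uniformly continuous weight $a\ge0$ observes the Schrödinger equation if and only if it is relatively dense.**

**Theorem 2.** *Let $M=\mathbb R^d/\Gamma$ be a flat torus, and let $\omega\subset M$ contain a ball of radius $r\le1/2$. For $0<T\le1$,*
$$\|u_0\|_{L^2(M)}^2\le\exp\Big(\frac{C_\Gamma\log^2(1/r)}{r^d\,T}\Big)\int_0^T\!\!\int_\omega|e^{it\Delta}u_0|^2\,dx\,dt .$$

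The order in $T$ is optimal when $\overline\omega\ne M$, by [Mi]. We do not claim optimality in $r$. For $d=2$ and $T=2\pi$ on the square torus, Tao [Ta] has a better dependence on $r$.

**Theorem 3.** *If $\Omega$ is $(\gamma,L)$-thick, $T>0$ and $s>2\pi d/\gamma$, then*
$$\|u_0\|_{H^{-s}}^2\le C\int_0^T\!\!\int_\Omega|e^{it\Delta}u_0|^2\,dx\,dt\qquad\text{for all }u_0\in L^2(\mathbb R^d).\tag{2}$$
*Conversely, if (2) holds for some $s\ge0$ and $T>0$, then $\Omega$ is thick.*

The next theorem answers Question 2 with no regularity assumption. As in [BJ, W, IS], the damped wave equation is taken with positive mass.

**Theorem 4.** *Let $0\le a\in L^\infty(\mathbb R^d)$ be relatively dense. There are $C,\beta>0$ such that every solution of $\partial_t^2v-\Delta v+v+a\,\partial_tv=0$ satisfies*
$$\|(v,\partial_tv)(t)\|_{H^1\times L^2}\le C(1+t)^{-\beta}\|(v,\partial_tv)(0)\|_{H^2\times H^1},\qquad t\ge0 .$$
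*If $a\ge c>0$ on a $(\gamma,L)$-thick set, any $\beta<\gamma/(4\pi d+2\gamma)$ is admissible. If $a\ge c>0$ on an $(r,L)$-dense set, in particular if $a$ is uniformly continuous, then $\beta=1/2$ is admissible.*

Relative density is necessary for any such decay [IS].

Finally, let $C_b^\infty$ denote the smooth functions that are bounded together with all their derivatives.

**Theorem 5.** *Let $V\in C_b^\infty(\mathbb R^d;\mathbb R)$. Assume that $d=2$, or that $V$ is almost periodic in the sense of Bohr. Then (1) holds with $e^{it(\Delta-V)}$ in place of $e^{it\Delta}$, for every $(r,L)$-dense $\Omega$ and every $T>0$.*

For $d=2$ this is the counterpart of the theorem of Burq and Zworski [BZ], with periodicity removed from both $V$ and $\Omega$.

We do not settle whether (2) holds with $s=0$ for all measurable thick sets. For $d\ge3$ that would include the free case of a conjecture on tori for spatial observation sets [BZh]. We also leave open general potentials for $d\ge3$.

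### Method

Our method resembles an idea of Burq and Zworski [BZ]: localize a poorly observed solution near one momentum, and average along the corresponding motion. On $\mathbb T^2$ the possible directions of concentration form a countable closed set, so one of them can be isolated. Without periodicity this argument is not available.

Instead we localize near every momentum $\xi$ and pass to the Galilean frame moving with $\xi$. The localization is a convolution with a kernel of small support, so it produces no error term. In the moving frame the observation set $\Omega-2t\xi$ is thick at each time. This gives a Hölder inequality with constants independent of $\xi$, and integrating it over $\xi$ gives (1). For potentials we select one frame, then average and reduce the dimension as in [BZ].

Several ingredients have precedents. Galilean transformations and holomorphic extension in time are used on tori by Burq and Zhu [BZh]. Low frequencies are treated through the heat equation in [SSY, LY2]. The limiting argument of Section 6 is in the spirit of Beurling's weak limits in sampling theory.

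## 2. A Hölder inequality for moving thick sets

We use Kovrijkine's form of the Logvinenko–Sereda theorem [K]. If $S$ is $(\gamma,1)$-thick and $\operatorname{supp}\hat f\subset\{|\eta|\le K\}$, then
$$\|f\|\le(2/\gamma)^{C_d(1+K)}\|f\|_{L^2(S)}.\tag{3}$$

For $T>0$, let
$$d\mu=\frac{T\,dt}{\pi(t^2+T^2)}.$$
This probability measure is the harmonic measure of the lower half-plane at $-iT$.

**Lemma 6.** *Let $F$ be bounded and continuous on $\{\operatorname{Im}\tau\le0\}$ and holomorphic in the interior. If $E\subset\mathbb R$ and $\mu(E)\ge\theta\in(0,1)$, then*
$$|F(-iT)|^2\le2\Big(\int_E|F|^2d\mu\Big)^\theta\Big(\int_{\mathbb R}|F|^2d\mu\Big)^{1-\theta}.$$

*Proof.* Shrink $E$ so that $\mu(E)=\theta$. Since $\log|F|^2$ is subharmonic and bounded above, $\log|F(-iT)|^2\le\int\log|F|^2d\mu$. Apply Jensen's inequality separately on $E$ and on its complement, and use $\theta^{-\theta}(1-\theta)^{-(1-\theta)}\le2$. ∎

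**Proposition 7.** *Let $\mathcal O\subset(0,T)\times\mathbb R^d$ be measurable, with every slice $\{x:(t,x)\in\mathcal O\}$, $0<t<T$, being $(\gamma,1)$-thick. Put $\theta=\gamma/(4\pi)$ and $A=C_d\log(2/\gamma)$, with $C_d$ large enough. For all $w_0\in L^2$ and $K\ge0$,*
$$\|e^{T\Delta}w_0\|^2\le e^{A(1+K)}\Big[\Big(\frac1T\iint_{\mathcal O}|e^{it\Delta}w_0|^2\Big)^\theta\|w_0\|^{2-2\theta}+e^{-2TK^2}\|w_0\|^2\Big].\tag{4}$$

No regularity of $\mathcal O$ in time is assumed. This is what will make the estimate uniform over Galilean frames.

*Proof.* By density we may take $w_0$ in the Schwartz class. Define
$$E_x=\{t:(t,x)\in\mathcal O\},\qquad S=\{x:|E_x|\ge\gamma T/2\}.$$
For a unit cube $Q$, Fubini's theorem gives
$$\gamma T\le\int_Q|E_x|\,dx\le T|S\cap Q|+\gamma T/2 .$$
Thus $S$ is $(\gamma/2,1)$-thick. On $(0,T)$ the density of $\mu$ lies between $1/(2\pi T)$ and $1/T$. In particular, $\mu(E_x)\ge\theta$ for $x\in S$.

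For $x\in S$, apply Lemma 6 with $E=E_x$ to
$$F_x(\tau)=(2\pi)^{-d/2}\int e^{ix\cdot\eta-i\tau|\eta|^2}\hat w_0(\eta)\,d\eta .$$
For real $t$ we have $F_x(t)=e^{it\Delta}w_0(x)$, while $F_x(-iT)=h(x)$ with $h=e^{T\Delta}w_0$. By unitarity, $\iint|F_x(t)|^2d\mu\,dx=\|w_0\|^2$. Integrating over $S$ and using Hölder's inequality gives
$$\|h\|_{L^2(S)}^2\le2\Big(\frac1T\iint_{\mathcal O}|e^{it\Delta}w_0|^2\Big)^\theta\|w_0\|^{2-2\theta}.\tag{5}$$

Split $h=h_1+h_2$ into frequencies $|\eta|\le K$ and $|\eta|>K$. Then $\|h_2\|\le e^{-TK^2}\|w_0\|$. Applying (3) to $h_1$ gives
$$\|h\|\le(4/\gamma)^{C_d(1+K)}\big(\|h\|_{L^2(S)}+\|h_2\|\big)+\|h_2\| .$$
Square this and insert (5). ∎

## 3. Averaging over Galilean frames

Write $e_\xi(x)=e^{-i\xi\cdot x}$. If $u(t)=e^{it\Delta}u_0$, Galilean invariance reads
$$e^{it\Delta}(e_\xi u_0)(x)=e^{-i(\xi\cdot x+t|\xi|^2)}u(t,x+2t\xi).\tag{6}$$
Let $d\nu=(2\pi)^{-d}d\xi$. For $g\in L^2\cap L^\infty$, $f\in L^2$ and each fixed $x$, Plancherel's theorem gives
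$$\int|g*(e_\xi f)|^2(x)\,d\nu(\xi)=\int|g(x-y)|^2|f(y)|^2dy.\tag{7}$$

### Proof of Theorem 1

By scaling we may take $L=1$, so that $r\le1/2$. We may also assume $T\le1$: for $T>1$, add the estimates on $\lfloor T\rfloor\ge T/2$ disjoint unit intervals. Normalize $\|u_0\|=1$ and set
$$X=\frac1T\int_0^T\!\!\int_\Omega|u|^2\,dx\,dt .$$

Let $B=B(0,r/2)$, $\gamma=|B|$ and $\varphi=\gamma^{-1/2}\mathbf 1_B$, so that $\|\varphi\|=1$. The closed set
$$\Omega'=\{x:x+B\subset\Omega\}$$
contains a ball of radius $r/2$ in each unit cube. Hence it is $(\gamma,1)$-thick. For $\xi\in\mathbb R^d$ put
$$w_0^\xi=\varphi*(e_\xi u_0),\qquad\mathcal O^\xi=\{(t,x):0<t<T,\ x+2t\xi\in\Omega'\}.$$
Each slice of $\mathcal O^\xi$ is a translate of $\Omega'$. So (4) applies to $w_0^\xi$ and $\mathcal O^\xi$, with constants independent of $\xi$. We integrate over $\xi$ each of the three quantities appearing in (4).

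By (6),
$$|e^{it\Delta}w_0^\xi|(x)=|\varphi*(e_\xi u(t))|(x+2t\xi).$$
Translating in $x$ and then applying (7), we get
$$\int\Big(\frac1T\iint_{\mathcal O^\xi}|e^{it\Delta}w_0^\xi|^2\Big)d\nu
=\frac1T\int_0^T\!\!\int_{\Omega'}\!\int\varphi(x-y)^2|u(t,y)|^2\,dy\,dx\,dt\le X.$$
The last inequality holds because $x\in\Omega'$ and $\varphi(x-y)\ne0$ imply $y\in\Omega$. Again by (7),
$$\int\|w_0^\xi\|^2d\nu=1,\qquad\int\|e^{T\Delta}w_0^\xi\|^2d\nu=\|e^{T\Delta}\varphi\|^2\ge c_d\gamma .$$
For the lower bound, note that $|\hat\varphi(\eta)|\ge(2\pi)^{-d/2}\gamma^{1/2}\cos(1/4)$ when $|\eta|\le1$, and that $T\le1$.

Integrating (4) against $\nu$ and using Hölder's inequality now gives
$$c_d\gamma\le e^{A(1+K)}\big(X^\theta+e^{-2TK^2}\big)\qquad\text{for all }K\ge0 .$$
Enlarge the dimensional constant in $A$ so that $A\ge1$ and $c_d\gamma\ge2e^{-A}$. Choose $K=2A/T\ge2$. Then
$$A(1+K)-2TK^2=A-3AK\le-A .$$
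It follows that $X^\theta\ge e^{-A(2+K)}\ge e^{-2AK}$, that is,
$$X\ge\exp\Big(-\frac{4A^2}{\theta T}\Big).$$
Since $\theta=c_dr^d$ and $A\le C_d\log(1/r)$, this is the stated estimate.

For optimality, suppose after a translation that $\Omega\cap B(0,\rho)=\emptyset$. Let $u_0$ be the normalized multiple of $e^{-|x|^2/(4T)}$. For $0\le t\le T$, the function $|u(t)|^2$ is a centred Gaussian probability density with variance $(T^2+t^2)/T\le2T$ in each coordinate. Hence $X\le2^{d/2}e^{-\rho^2/(8T)}$. ∎

### Proof of Theorem 2

The lift $\Omega\subset\mathbb R^d$ of $\omega$ is $(r,L)$-dense, with $L$ depending only on $\Gamma$. By density it suffices to treat a trigonometric polynomial $u_0$ on $M$. Let $u$ be the corresponding periodic solution.

Fix a Schwartz function $g$ with $\|g\|=1$, and put $g_\varepsilon(x)=\varepsilon^{d/2}g(\varepsilon x)$. Applying (6) to each Fourier mode of $u_0$ shows that
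$$\sup_{0\le t\le T}\|e^{it\Delta}(g_\varepsilon u_0)-g_\varepsilon u(t)\|\to0\qquad(\varepsilon\to0).$$
For a bounded $\Gamma$-periodic function $F$ we have $\int|g_\varepsilon|^2F\to|M|^{-1}\int_MF$. Apply Theorem 1 to $g_\varepsilon u_0$ and let $\varepsilon\to0$. The factor $1/T$ is absorbed in the exponential. ∎

## 4. Measurable sets: proof of Theorem 3

Scale to $L=1$ and fix $T\le1$. We prove (2) with $2T$ in place of $T$, which suffices. Constants may depend on $d,\gamma,T,s$. Since $s>d/(2\theta)$, we can choose $\alpha\in(0,\theta)$ with $s_0:=d/(2\alpha)<s$.

First, (4) implies
$$\|e^{T\Delta}w_0\|^2\le C\Big(\iint_{\mathcal O}|e^{it\Delta}w_0|^2\Big)^\alpha\|w_0\|^{2-2\alpha}.\tag{8}$$
To see this, normalize $\|w_0\|=1$ and let $X\le1$ be the time-averaged observation in (4). If $X=0$, let $K\to\infty$. Otherwise choose $K$ with $e^{-2TK^2}=X^\theta$, and use
$$e^{AK}\le Ce^{2TK^2(1-\alpha/\theta)}=CX^{\alpha-\theta}.$$

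Write $Y_T(f)=\int_0^T\int_\Omega|e^{it\Delta}f|^2$. Apply (8) with $w_0=e_\xi f$ and $\mathcal O=\{(t,x):0<t<T,\ x+2t\xi\in\Omega\}$. By (6),
$$\int e^{-2T|\eta-\xi|^2}|\hat f(\eta)|^2d\eta\le C\,Y_T(f)^\alpha\|f\|^{2-2\alpha}\qquad\text{for every }\xi .$$
Let $\Pi_N$ be the projection onto frequencies $|\eta|\le N$. Integration over $|\xi|\le N+1$ gives
$$\|\Pi_Nf\|^2\le CN^d\,Y_T(f)^\alpha\|f\|^{2-2\alpha},\qquad N\ge1.\tag{9}$$

Next we smooth in time. Take $0\le\rho\in C_c^\infty(0,T)$ with $\int\rho=1$, and set
$$f_N=\int\rho(\sigma)e^{i\sigma N^{-2}\Delta}u_0\,d\sigma=q(-N^{-2}\Delta)u_0,\qquad q(\lambda)=\int\rho(\sigma)e^{-i\sigma\lambda}d\sigma .$$
The function $q$ is Schwartz, and $|q|\ge\cos1>1/2$ on $[0,1]$. Thus $\|\Pi_Nu_0\|\le2\|\Pi_Nf_N\|$. Minkowski's inequality gives $Y_T(f_N)\le Y_{2T}(u_0)$.

Let $Z=\sup_{N\ge1}N^{-s_0}\|\Pi_Nu_0\|$, which is finite. The decay of $q$ gives
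$$\|f_N\|\le C\sum_{j\ge0}2^{-j(s_0+1)}\|\Pi_{2^jN}u_0\|\le CN^{s_0}Z .$$
Insert $f_N$ in (9). Since $d=2\alpha s_0$, the powers of $N$ cancel:
$$N^{-2s_0}\|\Pi_Nu_0\|^2\le C\,Y_{2T}(u_0)^\alpha Z^{2-2\alpha}.$$
Taking the supremum over $N$ gives $Z^2\le CY_{2T}(u_0)$. A dyadic summation gives $\|u_0\|_{H^{-s}}\le CZ$, because $s>s_0$. This proves (2).

Conversely, suppose $\Omega$ is not thick. Then there are points $x_n$ with $|(\Omega-x_n)\cap[-n,n]^d|\le1/n$. Fix $u_0\ne0$ and apply (2) to $u_0(\cdot-x_n)$. The left side is a positive constant, while the right side tends to zero. So (2) fails. ∎

## 5. Damped waves: proof of Theorem 4

The passage from observability to decay is standard; compare [W]. If $\int_Qa\ge2cL^d$ for all cubes of side $L$, then $\{a\ge c\}$ is $(c/\|a\|_\infty,L)$-thick. By Theorems 1 and 3, it therefore suffices to prove the following:

*If $a\ge c>0$ on $\Omega$, and (2) holds with $T=1$ and some $s\ge0$, then $\beta=1/(2s+2)$ is admissible.*

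For $f\in H^2$ and $E\in\mathbb R$ we have $\|e^{it\Delta}f-e^{-itE}f\|\le|t|\,\|(\Delta+E)f\|$. We also have the pointwise bound $1\le C\langle E\rangle^{s/2}\langle\eta\rangle^{-s}+\big||\eta|^2-E\big|$. With (2), these give
$$\|f\|\le C\langle E\rangle^{s/2}\big(\|(\Delta+E)f\|+\|f\|_{L^2(\Omega)}\big).\tag{10}$$

For real $\lambda$, let $P_\lambda=-\Delta+1-\lambda^2+i\lambda a$. The imaginary and real parts of $\langle P_\lambda f,f\rangle$ give
$$|\lambda|\,\|a^{1/2}f\|^2\le\|P_\lambda f\|\|f\|,\qquad\|f\|_{H^1}^2\le\lambda^2\|f\|^2+\|P_\lambda f\|\|f\|.\tag{11}$$
For $|\lambda|\ge1/2$, estimate (10) with $E=\lambda^2-1$ and the first inequality in (11) yield
$$\|f\|\le C|\lambda|^s\|P_\lambda f\|+C|\lambda|^{s+1/2}\|P_\lambda f\|^{1/2}\|f\|^{1/2}.$$
For $|\lambda|\le1/2$, the second inequality in (11) gives $\|f\|\le\frac43\|P_\lambda f\|$. Since $P_\lambda^*=P_{-\lambda}$, each $P_\lambda:H^2\to L^2$ is invertible, and
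$$\|P_\lambda^{-1}\|_{L^2\to L^2}\le C\langle\lambda\rangle^{2s+1}.$$
By (11) and duality, the norms of $P_\lambda^{-1}$ from $L^2$ to $H^1$ and from $H^{-1}$ to $L^2$ are at most $C\langle\lambda\rangle^{2s+2}$.

The damped equation defines a contraction semigroup on $H^1\times L^2$. Its generator is $\mathcal G(v,w)=(w,\Delta v-v-aw)$, with domain $H^2\times H^1$. The equation $(i\lambda-\mathcal G)(v,w)=(f,g)$ has the unique solution
$$v=P_\lambda^{-1}\big(g+(i\lambda+a)f\big),\qquad w=i\lambda v-f .$$
Since $P_\lambda w=i\lambda g+(\Delta-1)f$, we get
$$\|w\|\le C\langle\lambda\rangle^{2s+2}(\|f\|_{H^1}+\|g\|).$$
Pair the identity $(1-\Delta)v=g-(i\lambda+a)w$ with $v$, and use $i\lambda v=w+f$. This gives $\|v\|_{H^1}\le C(\|w\|+\|f\|+\|g\|)$. Therefore
$$\|(i\lambda-\mathcal G)^{-1}\|\le C\langle\lambda\rangle^{2s+2},\qquad\lambda\in\mathbb R .$$

The Borichev–Tomilov theorem [BT, Theorem 2.4] states that, for a bounded semigroup on a Hilbert space, a resolvent bound $O(\langle\lambda\rangle^p)$ on the whole imaginary axis implies $\|e^{t\mathcal G}\mathcal G^{-1}\|=O(t^{-1/p})$. Taking $p=2s+2$ completes the proof. ∎

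## 6. Potentials

### Two unique continuation statements

The first statement is known.

**(UC)** *Let $W_0\in C^\infty(\mathbb R^d)$ be independent of time, and let $I$ be an open interval. A smooth solution of $(i\partial_t+\Delta)v=W_0v$ on $I\times\mathbb R^d$ that vanishes on $I\times B$, for some ball $B$, vanishes identically.*

This follows from the Tataru–Robbiano–Zuily–Hörmander theorem, which gives local uniqueness across every hypersurface whose normal has a nonzero spatial component; see [FLL, Theorem 1.2]. Indeed, suppose $v(t_0,\cdot)\ne0$, and let $x_0$ be the centre of $B$. For large $R$, the function $|x-x_0|^2+R(t-t_0)^2$ attains its minimum on $\operatorname{supp}v$. At a minimum point $x\ne x_0$, which contradicts local uniqueness.

The second statement is a version for distributions of a classical Carleman argument. We include the proof.

**Lemma 8.** *Let $I,J$ be nonempty open intervals, and suppose $\partial_x^jW\in L^\infty(I\times\mathbb R)$ for all $j\ge0$. Let $f\in C(I;H^{-k}_{\rm loc}(\mathbb R))$, with $k\in\mathbb N$, solve $(i\partial_t+\partial_x^2)f=Wf$. If $f=0$ on $I\times J$, then $f=0$.*

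*Proof.* Write $P=i\partial_t+\partial_x^2$ and assume $0\in J$. The parts of $f$ on the two sides of $J$ each solve the equation. By reflection, we may therefore assume that $f$ is supported in $\{x\ge\delta\}$ for some $\delta>0$.

Let $\mathcal I$ denote integration in $x$ from $-\infty$. Put $\ell=k+2$ and $h=\mathcal I^\ell f$. Then $h\in C(I;H^2_{\rm loc})$ is supported in $\{x\ge\delta\}$. By the Leibniz rule,
$$Ph=\mathcal I^\ell(W\partial_x^\ell h)=\sum_{j=0}^\ell(-1)^j\binom\ell j\mathcal I^j\big((\partial_x^jW)h\big).$$
In particular $\partial_th\in L^2_{\rm loc}$. For each fixed $X>2$,
$$|Ph(t,x)|\le C\Big(|h(t,x)|+\int_0^x|h(t,x')|\,dx'\Big),\qquad0\le x\le X.\tag{12}$$

Fix $t_0\in I$ and set
$$y=x-X,\qquad\Phi=\tfrac12y^2-R(t-t_0)^2,\qquad D_j=\{0\le x\le X,\ \Phi\ge j\}\quad(j=1,2).$$
Choose $R$ so large that $D_1$ is a compact subset of $I\times\mathbb R$. We have $e^{\tau\Phi}Pe^{-\tau\Phi}=P_++P_-$, where
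$$P_+=i\partial_t+\partial_x^2+\tau^2y^2,\qquad P_-=2i\tau R(t-t_0)-\tau(2y\partial_x+1).$$
These operators are symmetric and antisymmetric respectively, and
$$[P_+,P_-]=-2\tau R-4\tau\partial_x^2+4\tau^3y^2 .$$
So for $\tau^2\ge R$ and $z\in C_c^\infty(\{|y|>1\})$,
$$\|(P_++P_-)z\|^2\ge\langle[P_+,P_-]z,z\rangle\ge\tau^3\|z\|^2 ,\tag{13}$$
with norms in $L^2(dt\,dx)$. By mollification, the outer inequality extends to $z$ compactly supported in $\{|y|>1\}$ with $z,\partial_tz,\partial_x^2z\in L^2$.

Let $\zeta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Apply (13) to $z=e^{\tau\Phi}\zeta(\Phi)h\,\mathbf 1_{x<X}$, which is supported in $D_1$. The commutator $[P,\zeta(\Phi)]h$ is supported where $\Phi\le2$, so it contributes $O(e^{2\tau})$. Since $\Phi$ decreases in $x$ on $[0,X]$, (12) gives
$$\|e^{\tau\Phi}Ph\|_{L^2(D_1)}\le C\|e^{\tau\Phi}h\|_{L^2(D_1)}$$
uniformly in $\tau$. Hence
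$$\tau^{3/2}\|e^{\tau\Phi}h\|_{L^2(D_2)}\le C\|e^{\tau\Phi}h\|_{L^2(D_2)}+Ce^{2\tau}.$$
Letting $\tau\to\infty$ shows that $h=0$ on $D_2$. Since $t_0$ and $X$ are arbitrary, $h=0$, and so $f=0$. ∎

### Proof of Theorem 5

For $m\in\mathbb Z$, let $\Sigma^m$ be the space with norm $\|f\|_m=\|(-\Delta+|x|^2)^{m/2}f\|$. For $m\ge0$ this norm is equivalent to $\sum_{|\alpha|+|\beta|\le m}\|x^\alpha\partial^\beta f\|$, and $\Sigma^{-m}$ is the dual of $\Sigma^m$. We use three standard facts.

**(a)** The inclusion $\Sigma^m\subset\Sigma^{m-1}$ is compact, and $\Delta$ maps $\Sigma^m$ to $\Sigma^{m-2}$. A bounded subset of $C_b^\infty$ acts by uniformly bounded multiplication operators on $\Sigma^m$.

**(b)** For a smooth real potential $W(t,x)$ that is bounded together with all its $x$-derivatives, the propagator between any two times in $[0,T]$ is bounded on $\Sigma^m$. The bound involves no time derivative of $W$. For $m\ge0$, commute $x^\alpha\partial^\beta$ with the equation and apply Gronwall's lemma. For $m<0$, use duality.

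**(c)** For $z=(y,\xi)$ put $\pi_zf(x)=e^{-i\xi\cdot x}f(x+y)$. If $m>d$, then
$$\int_{\mathbb R^{2d}}\|\pi_zf\|_{-m}^2\,dz=c_m\|f\|^2,\qquad0<c_m<\infty .$$
Indeed, by (7), each normalized Hermite function $h_k$ satisfies $\int|\langle\pi_zf,h_k\rangle|^2dz=(2\pi)^d\|f\|^2$, and $\sum_{k\in\mathbb N^d}(2|k|+d)^{-m}<\infty$.

**Step 1: selecting a frame.** Mollifying $\mathbf 1_{\Omega'}$ at scale $r/4$ gives $\chi\in C_b^\infty$ with $0\le\chi\le\mathbf 1_\Omega$ and $\int_Q\chi\ge c>0$ for all cubes $Q$ of side $L$. If the theorem fails, there are solutions $u_n$ of $(i\partial_t+\Delta)u_n=Vu_n$ with
$$\|u_n(0)\|=1,\qquad\int_0^T\|\chi u_n(t)\|^2dt\le1/n .$$
For $z=(y,\xi)$ define
$$u_n^z(t)=e^{-it|\xi|^2}\pi_{(y+2t\xi,\,\xi)}u_n(t),\qquad V^z=V(x+y+2t\xi),\qquad\chi^z=\chi(x+y+2t\xi).$$
Then $(i\partial_t+\Delta)u_n^z=V^zu_n^z$.

Fix $m=d+1$. The map $(y,\xi)\mapsto(y+2t\xi,\xi)$ preserves measure, so (c) gives
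$$\int\frac1{c_m}\Big(\|u_n^z(0)\|_{-m}^2+n\int_0^T\|\chi^zu_n^z\|_{-m}^2dt\Big)dz\le2<\int\frac3{c_{m+1}}\|u_n^z(0)\|_{-m-1}^2\,dz .$$
Choose $z_n=(y_n,\xi_n)$ at which the left integrand is smaller than the right one. Write $V_n=V^{z_n}$, $\chi_n=\chi^{z_n}$ and $v_n=u_n^{z_n}/\|u_n^{z_n}(0)\|_{-m-1}$. Using (b) forward and backward in time, we obtain
$$\|v_n(t)\|_{-m}\le C,\qquad\|v_n(t)\|_{-m-1}\ge1/C\quad(0\le t\le T),\qquad\int_0^T\|\chi_nv_n\|_{-m}^2dt\le C/n .$$

**Step 2: passing to the limit.** By the equation, $\partial_tv_n$ is bounded in $\Sigma^{-m-2}$. By (a), interpolation and the Arzelà–Ascoli theorem, a subsequence converges in $C([0,T];\Sigma^{-m-1})$ to some $v$. The lower bound above shows that
$$v(t)\ne0\qquad\text{for every }t\in[0,T].\tag{14}$$
We may also assume that $V_n\rightharpoonup W$ and $\chi_n\rightharpoonup b$ weak-$*$ in $L^\infty((0,T)\times\mathbb R^d)$. All $x$-derivatives of $W$ and $b$ are bounded. Moreover $b\ge0$, and $\int_{[0,L]^d}b(t,x)\,dx\ge c$ for almost every $t$.

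For a test function $\psi(t,x)$, the sequence $V_n\psi$ is bounded in $L^2(0,T;\Sigma^{m+1})$ and converges weakly there to $W\psi$. Pairing with the strongly convergent sequence $v_n$ shows that $V_nv_n\to Wv$ in distributions. The same argument applies to $\chi_n$. Thus
$$(i\partial_t+\Delta)v=Wv,\qquad bv=0 .$$

**Step 3: the averaged coefficients.** After a further extraction, one of the following holds.

- **Case A.** $W(t,x)=W_0(x+2t\eta)$ for some $\eta\in\mathbb R^d$ and $W_0\in C_b^\infty$.
- **Case B.** $d=2$, and both $W$ and $b$ are invariant under translations in a fixed direction $e$.

If $\xi_n$ has a bounded subsequence, we obtain Case A by extracting limits of $\xi_n$ and of $V(\cdot+y_n)$.

If $|\xi_n|\to\infty$, assume that $\xi_n/|\xi_n|\to e$. Then
$$\frac{\xi_n}{|\xi_n|}\cdot\nabla_xV_n=\frac{\partial_tV_n}{2|\xi_n|}\longrightarrow0$$
in distributions, and likewise for $\chi_n$. For $d=2$ this gives Case B.

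Finally, let $V$ be almost periodic. It is a uniform limit of trigonometric polynomials $p_j$, whose frequencies lie in a countable set $\Lambda$. By a diagonal extraction, for each $k\in\Lambda$ the sequence $e^{ik\cdot y_n}$ converges and $k\cdot\xi_n$ converges in $[-\infty,\infty]$.

The vectors $k\in\mathbb R^d$ for which $k\cdot\xi_n$ has a finite limit form a linear subspace. On it the limit is linear, so it equals $k\cdot\eta$ for some $\eta$. For the remaining $k\in\Lambda$, the function $e^{ik\cdot(x+y_n+2t\xi_n)}$ tends weak-$*$ to zero. Hence $p_j(x+y_n+2t\xi_n)$ tends weak-$*$ to a function of $x+2t\eta$ alone. This function is within $\|V-p_j\|_\infty$ of $W$. Letting $j\to\infty$ gives Case A.

**Step 4: vanishing on an open set.** The functions $b(t,\cdot)$ are uniformly Lipschitz, and their integrals over a fixed cube are at least $c$. So there are finitely many balls $B_1,\dots,B_N$ such that, for almost every $t$, $b(t,\cdot)>0$ on one of them. Put $U_j=B_j$ in Case A and $U_j=B_j+\mathbb Re$ in Case B.

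Since $bv=0$, the closed sets $\{t\in[0,T]:v(t)|_{U_j}=0\}$ cover almost all of $[0,T]$. Their union is closed, so they cover all of it. One of them therefore contains an open interval $I$, and $v=0$ on $I\times U_j$.

**Step 5: the contradiction.** In Case A, put
$$\tilde v(t,x)=e^{i(\eta\cdot x-t|\eta|^2)}v(t,x-2t\eta).$$
It solves $(i\partial_t+\Delta)\tilde v=W_0\tilde v$ and vanishes on the product of an interval and a ball. Its mollifications in time solve the same equation, and they are smooth by elliptic regularity in $x$. By (UC) they vanish on $I'\times\mathbb R^d$ for a fixed smaller interval $I'$. Hence so does $\tilde v$, contradicting (14).

In Case B, rotate so that $e=(0,1)$. Then $W=W(t,x_1)$, and $v=0$ on $I\times J\times\mathbb R$ for an interval $J$. For $g\in\mathcal S(\mathbb R)$ define, as a distributional pairing in $x_2$,
$$f_g(t,x_1)=\int v(t,x_1,x_2)\,\overline{e^{it\partial_{x_2}^2}g(x_2)}\,dx_2 .$$
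Then $f_g\in C(I;H^{-m-1}_{\rm loc}(\mathbb R))$ solves $(i\partial_t+\partial_{x_1}^2)f_g=Wf_g$ and vanishes on $I\times J$. Lemma 8 gives $f_g=0$ for every $g$. Thus $v(t)=0$ for $t\in I$, again contradicting (14). ∎
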